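# Stability of NLS multi-solitons in the energy space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that outgoing sums of solitons of the $L^2$-subcritical pure power nonlinear Schrödinger equation are orbitally stable in $H^1(\mathbb R^d)$, in every dimension, provided $|v_j-v_k|^2>4|\omega_j-\omega_k|$. This removes the flatness assumption of Martel, Merle and Tsai, which excludes every subcritical power. In dimension one, for solitons without internal modes or resonances, we prove asymptotic stability in $H^1$ for arbitrary distinct velocities. This covers the cubic–quintic equation and, conditionally, every power $p>5$. The main tool is a monotonicity formula whose cutoffs are selected by the solution. It also shows that every bounded solution of an energy-subcritical NLS has an asymptotic velocity distribution.

## 1. Introduction

### 1.1 Setting

We consider
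$$i\partial_tu+\Delta u+g(u)=0,\qquad g(u)=f(|u|^2)u,\qquad x\in\mathbb R^d. \tag{1}$$
The function $f$ is real, continuous on $[0,\infty)$ and $C^1$ on $(0,\infty)$, with
$$|f(s)|+s|f'(s)|\lesssim s^{a_1}+s^{a_2},\qquad 0<a_1\le a_2,\quad (d-2)a_2<2 .$$
Put $F(s)=\int_0^sf$ and $(u,w)=\operatorname{Re}\int u\bar w$. Equation (1) is locally well posed in $H^1$. It conserves mass, momentum and the energy $E=\int|\nabla u|^2-F(|u|^2)$ [Ca].

A *profile* of frequency $\omega>0$ is a positive radial solution $Q\in H^2\cap L^\infty$ of $-\Delta Q+\omega Q=g(Q)$ such that $Q$ and $\nabla Q$ decay exponentially. Let $\mathcal L=-\Delta+\omega-g'(Q)$, a real-linear operator. We say that $\mathcal L$ is *coercive modulo* a finite set $\Xi\subset L^2$ if
$$(\mathcal L\eta,\eta)\ge c\|\eta\|_{H^1}^2-C\sum_{\xi\in\Xi}(\eta,\xi)^2 .$$
We call $Q$ *stable* if this holds with $\Xi=\{Q,iQ,\partial_1Q,\dots,\partial_dQ\}$. For $g(u)=|u|^{p-1}u$ with $1<p<1+4/d$, the ground states are stable in this sense [We, Kw, CGNT].

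Fix $N\ge2$, profiles $Q_j$ of frequencies $\omega_j$, and distinct velocities $v_j\in\mathbb R^d$. Write
$$\mathcal T_j[y,\gamma]\xi=e^{i(v_j\cdot(x-y)/2+\gamma)}\xi(x-y),\qquad R_j[y,\gamma]=\mathcal T_j[y,\gamma]Q_j .$$

### 1.2 Previous results

Solutions converging to a sum of solitons were constructed by Martel–Merle [MM] for subcritical powers and by Côte–Martel–Merle [CMM] for supercritical powers.

**Stability in $H^1$.** Martel, Merle and Tsai [MMT] proved orbital stability for $d\le3$ under a condition on the relative speeds and a flatness condition on $f$ at zero. Flatness excludes all subcritical powers, as well as the cubic–quintic equation on the line. To my knowledge, the only subcritical power for which $H^1$ stability was known is the integrable case $d=1$, $p=3$; see [KT].

**Asymptotic stability.** For localized perturbations, and under spectral assumptions, this was proved for $d\ge3$ in [Pe2, RSS] and for two fast solitons on the line in [Pe1]. Chen and Moutinho developed the linear theory of one-dimensional charge transfer models with arbitrary distinct velocities [CM1, CM2]. With it they constructed a codimension-$N$ manifold of scattering solutions for $p>13/2$, with data in a weighted space [CM3]. Martel [Ma] proved asymptotic stability in $H^1$ of a single cubic–quintic soliton of frequency $\omega\le1/8$.

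### 1.3 New results

Call $(x_1,\dots,x_N)$ *$D$-outgoing* if there are $\beta_j\in\mathbb R$ with
$$(v_j-v_k)\cdot x_j+\beta_j-\beta_k\ge D\qquad(j\ne k).$$
For any points $x_j$, the configuration $(x_j+v_jT)_j$ is $cT$-outgoing for large $T$: take $\beta_j=-|v_j|^2T/2$. If $d=1$, $v_1<\dots<v_N$ and $x_{j+1}-x_j\ge D$, then $(x_j)$ is $cD$-outgoing.

For initial data $u_0$, set
$$\delta=\Big\|u_0-\sum_jR_j[x_j,\gamma_j^0]\Big\|_{H^1}.$$

**Theorem 1.** *Let $d\ge1$, let the $Q_j$ be stable, and assume*
$$|v_j-v_k|^2>4|\omega_j-\omega_k|\qquad(j\neq k). \tag{V}$$
*There are $\delta_0,D_0,c,C>0$ with the following property. If $(x_j)$ is $D$-outgoing, $D\ge D_0$ and $\delta\le\delta_0$, then $u$ exists for all $t\geq0$, and there are $C^1$ functions $y_j,\gamma_j$ such that*
$$\Big\|u(t)-\sum_jR_j[y_j(t),\gamma_j(t)]\Big\|_{H^1}+\sum_j|\dot y_j(t)-v_j|\le C(\delta+e^{-cD}),\qquad t\ge0. \tag{2}$$

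This applies to **every subcritical power in every dimension**. For $d=1$, (V) is the speed condition of [MMT]. For equal frequencies it only says that the velocities are distinct. By continuous dependence on finite time intervals, the multi-solitons of [MM] that satisfy (V) are forward orbitally stable.

The next theorem removes (V). Let $d=1$ and $g\in C^3(\mathbb R^2;\mathbb R^2)$. By the implicit function theorem, each $Q_j$ lies on a branch of profiles $Q_\omega$ that is $C^2$ in an exponentially weighted $H^3$ space. Put $\mathfrak m(\omega)=\|Q_\omega\|_2^2$, suppressing the dependence of the branch on $j$. Write $\mathcal L(a+ib)=L_+a+iL_-b$. We use the hypothesis

> **(N)** For real $\lambda\ne0$, the system $L_+a=\lambda b$, $L_-b=\lambda a$ has no nonzero solution with $a',b'\in L^2(\mathbb R)$.

For such a solution, $(-\partial_x^2+\omega\mp\lambda)(a\pm b)$ decays exponentially. Hence $a$ and $b$ converge exponentially to constants at each end, and these constants vanish unless $|\lambda|=\omega$. So (N) says that there are no internal modes, embedded eigenvalues or threshold resonances.

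**Theorem 2.** *Let $d=1$, $g\in C^3$, and let $v_1<\dots<v_N$ be arbitrary. Assume that each $Q_j$ satisfies (N) and $\mathfrak m'(\omega_j)\ne0$. There are $\varrho,\delta_0,D_0,c,C>0$ such that the following holds for $D\ge D_0$.*

*(a) Suppose that for each $t\ge0$, $u(t)$ is within $H^1$ distance $\varrho$ of a sum $\sum R_j[y_j,\gamma_j]$ with $y_{j+1}-y_j\ge D$. Then there are constants $\omega_j^+,v_j^+$ and functions $y_j(t),\gamma_j(t)$ such that*
$$u(t,x)-\sum_je^{i(v_j^+(x-y_j(t))/2+\gamma_j(t))}Q_{\omega_j^+}(x-y_j(t))\longrightarrow0\qquad(t\to\infty),$$
*uniformly on $\{\min_j|x-y_j(t)|\le K\}$ for every $K$. If $f(s)=O(s^2)$ at zero, the convergence is uniform on $\mathbb R$.*

*(b) If all $\mathfrak m'(\omega_j)>0$, $x_{j+1}-x_j\ge2D$ and $\delta\le\delta_0$, then (2) holds and (a) applies.*

*(c) Let $g(u)=|u|^{p-1}u$ with $p>5$, and let $Z_j^+$ be the unstable eigenfunction at $Q_j$. If $x_{j+1}-x_j\ge2D$ and $\delta\le\delta_0$, there is $\vartheta\in\mathbb R^N$ with $|\vartheta|\le C(\delta+e^{-cD})$ such that (2) and (a) hold for the solution with data $u_0+\sum\vartheta_j\mathcal T_j[x_j,\gamma_j^0]Z_j^+$.*

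Hypothesis (N) holds for all $p>5$ by Krieger–Schlag [KS, §9]. In §5 we verify the hypotheses of (b) for $g(u)=|u|^2u-|u|^4u$ and all $\omega_j\in(0,1/8]$.

The last theorem needs neither smallness nor any assumption about solitons.

**Theorem 3.** *Let $u$ be any solution of (1) with $\sup_{t\ge0}\|u(t)\|_{H^1}<\infty$. There is a finite measure $\mu$ on $\mathbb R^d$ such that, for every bounded continuous $\phi$,*
$$\lim_{t\to\infty}\int\phi(x/t)|u(t,x)|^2dx=\int\phi\,d\mu .$$

This is a nonlinear analogue of the existence of the asymptotic velocity in $N$-body scattering [De].

**Scope.** I do not know whether (V) can be dropped for solitons with internal modes. Compared with [CM3], Theorem 2 covers the whole range $p>5$, needs no weights, and describes every solution that stays close to the soliton family. It does not assert the decay rates, $L^2$ scattering or Lipschitz manifold structure obtained there for weighted data.

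### 1.4 The idea

The method of [MMT] uses the almost monotonicity of the momentum on one side of a wall placed between two solitons. Without flatness, the perturbation can contain small solitons that sit on the wall, and the resulting error is not integrable in time.

We let the solution move the wall, by maximizing a penalized virial functional over its position. Taking a maximum preserves convexity in time. Maximality also forces the mass near the wall to be small, which makes the error integrable. The idea of maximizing over convex functions to avoid cutting through clusters is inspired by Graf's construction in linear $N$-body theory [Gr].

## 2. A monotonicity formula with moving walls

Put $\rho=|u|^2$, $J=2\operatorname{Im}(\bar u\nabla u)$ and $\Pi(\rho)=\rho f(\rho)-F(\rho)$. Solutions in $H^1$ satisfy, in the sense of distributions,
$$\partial_t\rho+\operatorname{div}J=0,\qquad \partial_tJ+4\operatorname{div}\operatorname{Re}(\nabla u\otimes\nabla\bar u)=\nabla(\Delta\rho+2\Pi(\rho)). \tag{3}$$
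Throughout the paper, $\tau=t+D$.

**Lemma 4.** *Fix $(v_j,e_j)\in\mathbb R^d\times\mathbb R$ for $1\le j\le N$, and fix $K,c>0$. There are $\nu,C,D_0>0$ with the following property. Let $D\ge D_0$ and $\beta_j\in\mathbb R$, and set*
$$\ell_j=v_j\cdot x-e_jt+\beta_j,\qquad \Omega_j(t)=\{x:\ell_j>\ell_k+c\tau\ \ \forall k\ne j\},\qquad \Omega_0=\mathbb R^d\setminus\bigcup_{j\ge1}\Omega_j .$$
*Let $u$ solve (1) on $[0,T]$ or $[0,\infty)$, with $\|u(t)\|_{H^1}\le K$. Suppose that for some $\alpha\in(0,K]$ and constants $\bar M_j$,*
$$\int_{\Omega_0(t)}\big(|\nabla u|^2+|u|^2\big)\le\alpha^2,\qquad\Big|\int_{\Omega_j(t)}\rho-\bar M_j\Big|\le\alpha^2\quad(j\ge1) \tag{4}$$
*at all times. Then there are functions $\varphi_j(t,x)\ge0$ with $\sum\varphi_j=1$ and $\varphi_j=1$ on $\Omega_j(t)$, such that*
$$I(t)=\sum_j\int\varphi_j\,(v_j\cdot J-e_j\rho)\,dx$$
*satisfies $I(t_2)\ge I(t_1)-C\alpha^2(t_1+D)^{-\nu}$ whenever $t_1\le t_2$.*

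**Proof.**

*Step 1: a penalized functional.* Let $m$ be the convolution of $z\mapsto\max_jz_j$ with a smooth even probability density supported in $[-\frac12,\frac12]^N$. Let $\operatorname{gap}z$ be the difference between the two largest coordinates of $z$. Then $m$ is smooth and convex, and
$$\max z\le m(z)\le\max z+\tfrac12,\qquad m(z)=\max z\ \text{ if }\operatorname{gap}z\ge1,\qquad\partial_jm\ge0,\qquad\sum_j\partial_jm=1 .$$
The functions $\partial_jm$ and $r=m-z\cdot\nabla m$ are sums of convolutions of bounded $0$-homogeneous functions with test functions. They are therefore bounded, and remain so after applying $\partial_k$ or $z\cdot\nabla$ any number of times. Also, $r=0$ where $\operatorname{gap}z\ge1$.

For $b\in\mathbb R^N$, put
$$L=\sqrt\tau,\qquad z=\frac{\ell(t,x)+b}{L},\qquad A(t,x,b)=L\,m(z).$$
Then $\nabla A=\sum v_j\partial_jm(z)$ and $A_t=-\sum e_j\partial_jm(z)+\dot L\,r(z)$. With $\theta\in(\frac12,1)$ to be chosen, define
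$$h(t,b)=\int[A(0,x,b)-A(0,x,0)]\rho(0)+\int_0^t\!\!\int(A_t\rho+\nabla A\cdot J)-\bar M\cdot b-\alpha^2\tau^{-\theta}|b|^2 .$$
The first two terms are a renormalization of $\int A\rho$, which need not converge. By (3),
$$h(t,b)-h(t,0)=\int[A(t,x,b)-A(t,x,0)]\rho(t)-\bar M\cdot b-\alpha^2\tau^{-\theta}|b|^2. \tag{5}$$

With $U=(u,-2i\nabla u)$, the laws (3) also give
$$\partial_t^2h=\int\Big[\nabla_{t,x}^2A(U,\bar U)-\rho\,\Delta^2A-2\Pi(\rho)\Delta A\Big]-\theta(\theta+1)\alpha^2\tau^{-\theta-2}|b|^2 .$$
The function $(y,L)\mapsto Lm(y/L)$ is jointly convex. Hence $\nabla^2_{t,x}A$ is a nonnegative matrix plus the term $\ddot L\,r(z)$ in the $tt$ entry.

If $|b|\le c\tau/4$ and $D$ is large, then $\partial_jm(z)=1$ on $\Omega_j(t)$ and $\{\operatorname{gap}z\le5\}\subset\Omega_0(t)$. For such $b$, (4) yields
$$\partial_t^2h\ge-C\alpha^2\tau^{-3/2}-C\alpha^2\tau^{-\theta-2}|b|^2-\frac CL\int_{\{\operatorname{gap}z\le1\}}|\Pi(\rho)|. \tag{6}$$

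*Step 2: the mass near a maximizing wall is small.* For each integer $n$ in the time interval, let $b_n$ maximize $h(n,\cdot)$ over $|b|\le c\tau/4$. In Steps 2 and 3, $\tau$ and $L$ are evaluated at $t=n$.

On this ball, (4) gives $|\int\partial_jm(z)\rho-\bar M_j|\le2\alpha^2$. Since $h(n,b_n)\ge h(n,0)$, (5) implies
$$|b_n|\le2\sqrt N\,\tau^\theta. \tag{7}$$

Let $\mathbf 1_j$ be the $j$-th basis vector. For large $D$, the points $b_n\pm6L\mathbf 1_j$ lie in the ball. Comparing $h(n,b_n)$ with the values at these two points gives
$$L\int\big[m(z+6\mathbf 1_j)+m(z-6\mathbf 1_j)-2m(z)\big]\rho(n)\le72\,\alpha^2\tau^{-\theta}L^2 .$$
The bracket is nonnegative by convexity. If $z_j=\max z$ and $\operatorname{gap}z\le4$, it is at least $(z_j+6)+(z_j-4)-(2z_j+1)=1$. Summing over $j$, we obtain
$$\int_{\{\operatorname{gap}z(n,x,b_n)\le4\}}\rho(n)\lesssim\alpha^2\eta,\qquad\eta:=\tau^{1/2-\theta}. \tag{8}$$

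*Step 3: the nonlinear error is integrable.* Choose $\psi(x)$ equal to $1$ where $\operatorname{gap}z(n,x,b_n)\le2$, supported in the set in (8), and with $|\nabla^k\psi|\lesssim L^{-k}$. For $|t-n|\le1$, its support lies in $\Omega_0(t)$, and $\psi=1$ where $\operatorname{gap}z(t,x,b_n)\le1$.

The function $w=\psi u$ satisfies $\|w\|_{H^1}\lesssim\alpha$ and
$$i\partial_tw+\Delta w=-f(|u|^2)w+2\nabla\psi\cdot\nabla u+u\Delta\psi .$$
The last two terms have $L^2$ norm $O(\alpha/L)$, which is $O(\alpha\eta^{1/2})$.

For $q\in\{2+2a_1,2+2a_2\}$, put $s=d(\frac12-\frac1q)\in(0,1)$. The pair $(2/s,q)$ is Strichartz admissible, with time exponent greater than $2$. Moreover,
$$\||u|^{q-2}w\|_{q'}\le\|u\|_q^{q-2}\|w\|_q\lesssim\|w\|_q .$$
So the potential term can be absorbed in the Strichartz estimates on short time intervals whose length depends only on $K$, $f$ and $d$. Starting from (8) and iterating, we obtain on $|t-n|\le1$
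$$\|w\|_{L^\infty_tL^2_x}+\|w\|_{L^2_tL^q_x}\lesssim\alpha\eta^{1/2}.$$
The Gagliardo–Nirenberg inequality then gives $\|w\|_{L^\infty_tL^q_x}\lesssim\alpha\eta^{(1-s)/2}$.

Let $k>0$ be the smaller of the two values of $(1-s)(q-2)/2$. It does not depend on $\theta$. We conclude that
$$\frac1L\int_{|t-n|\le1}\int_{\{\operatorname{gap}z\le1\}}|\Pi(\rho)|\lesssim\frac{\alpha^2\eta^{1+k}}L=\alpha^2\tau^{-\theta-k(\theta-1/2)} .$$
Fix $\theta<1$ so that $\theta+k(\theta-\frac12)>1$. By (6) and (7), there is $\nu\in(0,1-\theta]$ with
$$\int_{|t-n|\le1}\big(\partial_t^2h(t,b_n)\big)_-\,dt\lesssim\alpha^2(n+D)^{-1-\nu}. \tag{9}$$

*Step 4: switching walls has a favorable sign.* The $C^1$ function $t\mapsto h(t,b_{n+1})-h(t,b_n)$ is $\le0$ at $n$ and $\ge0$ at $n+1$. It therefore has a zero $t_n\in[n,n+1]$ at which its derivative is nonnegative.

Put $b(t)=b_n$ on $[t_{n-1},t_n)$, with $t_{-1}=0$. On a finite time interval, keep the last value up to $T$. Then $H(t)=h(t,b(t))$ is continuous and piecewise $C^2$, and all jumps of $H'$ are nonnegative. Summing (9) gives
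$$H'(t')\ge H'(t)-C\alpha^2(t+D)^{-\nu}\qquad(t\le t').$$
Finally, set $\varphi_j=\partial_jm(z(t,x,b(t)))$. By (4) and (7),
$$H'=I+\dot L\int r(z)\rho+\theta\alpha^2\tau^{-\theta-1}|b|^2=I+O(\alpha^2\tau^{-\nu}).\qquad\blacksquare$$

**Proof of Theorem 3.** Let $K>0$ bound $\|u(t)\|_{H^1}$, and let $\mu_t$ be the image of $\rho(t)\,dx$ under $x\mapsto x/t$. By (3),
$$\int_{|x|>2Rt}\rho(t)\le\int_{|x|>Rt}\rho(0)+CK^2/R .$$
So the family $(\mu_t)_{t\ge1}$ is tight.

Fix $\xi\in\mathbb R^d$ and $\sigma\in\mathbb R$. Apply Lemma 4 with $\ell_1=\xi\cdot x-\sigma t$, $\ell_2=0$, $\alpha=K$ and $\bar M_j=0$. Then (4) is automatic. The function $I$ is bounded and almost increasing, so it converges. Hence $H(t)/t$ converges. By (5) and (7), $H(t)-h(t,0)=O(\tau^\theta)$, so $h(t,0)/t$ converges.

For two values $\sigma<\sigma'$, with the same $D$, (3) gives
$$\frac{h_\sigma(t,0)-h_{\sigma'}(t,0)}t=\int\big[(\xi\cdot y-\sigma)_+-(\xi\cdot y-\sigma')_+\big]d\mu_t(y)+O(t^{-1/2}).$$
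These integrals therefore converge, and they determine all one-dimensional projections of a subsequential limit. By the Cramér–Wold theorem, all subsequential limits coincide. $\blacksquare$

## 3. Proof of Theorem 1

Let $B_j(t)$ be the ball with center $x_j+v_jt$ and radius $r_0\tau$. Here $r_0$ is small enough that the doubled balls are disjoint; see (11) below. Let $\psi_j$ be a fixed bump function rescaled to $B_j$, with $0\le\psi_j\le1$, supported in $B_j$ and equal to $1$ on $\frac12B_j$. Put $\psi_0=1-\sum_{j\geq1}\psi_j$ and
$$M_j=\int\psi_j\rho,\qquad P_j=\int\psi_jJ .$$

A measurable partition of unity $\varphi=(\varphi_1,\dots,\varphi_N)$ is *adapted* if $\varphi_j=1$ on $\frac12B_j$. With $e_j=\frac12|v_j|^2+2\omega_j$, define, as in [MMT],
$$\mathcal S^\varphi=\sum_j\int\varphi_j\Big(|(\nabla-\tfrac i2v_j)u|^2+\omega_j\rho\Big)-\int F(\rho)=E-\frac12\sum_j\int\varphi_j(v_j\cdot J-e_j\rho). \tag{10}$$
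Let $S_*=\sum_j\int|\nabla Q_j|^2+\omega_jQ_j^2-F(Q_j^2)$.

**Lemma 5.** *Suppose that each $\mathcal L_j$ is coercive modulo $\Xi_j$. Let $u=\sum R_j[y_j,\gamma_j]+\varepsilon$, with $y_j\in\frac14B_j$, $\|\varepsilon\|_{H^1}$ small and $D$ large. Put $\eta_j=\mathcal T_j[y_j,\gamma_j]^{-1}\varepsilon$. Then, uniformly over adapted partitions,*
$$c\|\varepsilon\|_{H^1}^2-C\sum_j\sum_{\xi\in\Xi_j}(\eta_j,\xi)^2-Ce^{-c\tau}\le\mathcal S^\varphi-S_*\le C\|\varepsilon\|_{H^1}^2+Ce^{-c\tau}.$$

**Proof.** Outside $\frac12B_j$, the soliton $R_j$ is $O(e^{-c\tau})$ in $H^1\cap L^\infty$. Expand (10) in $\varepsilon$. The constant term is $S_*+O(e^{-c\tau})$, and the linear term is $O(e^{-c\tau})$ by the profile equations. By the continuity and growth of $g'$, the rest is $\mathcal Q(\varepsilon)+o(1)\|\varepsilon\|_{H^1}^2$, where
$$\mathcal Q(\varepsilon)=\sum_j\int\varphi_j\Big(|(\nabla-\tfrac i2v_j)\varepsilon|^2+\omega_j|\varepsilon|^2\Big)-\sum_j(g'(R_j)\varepsilon,\varepsilon).$$
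This gives the upper bound.

Choose $\chi_0,\dots,\chi_N$ with $\sum\chi_j^2=1$ and $|\nabla\chi_j|\lesssim1/\tau$, such that for $j\ge1$ the function $\chi_j$ is supported in $\frac12B_j$ and equals $1$ on $\frac38B_j$. Then
$$\mathcal Q(\varepsilon)=\sum_{j\ge0}\mathcal Q(\chi_j\varepsilon)+O(\tau^{-1})\|\varepsilon\|_{H^1}^2 .$$
No derivative falls on $\varphi$ in this identity. Up to exponentially small errors, the term $j=0$ is at least $c\|\chi_0\varepsilon\|^2_{H^1}$, and each term $j\ge1$ is the form of $\mathcal L_j$ evaluated at $\mathcal T_j^{-1}(\chi_j\varepsilon)$. Apply coercivity and sum. Removing $\chi_j$ from the scalar products costs $o(1)\|\varepsilon\|_2^2$. $\blacksquare$

We now prove Theorem 1. Take the $\beta_j$ from the outgoing condition. For $x\in2B_j(t)$ and $k\neq j$, condition (V) gives
$$\ell_j-\ell_k\ge D+\Big(\tfrac12|v_j-v_k|^2-2(\omega_j-\omega_k)\Big)t-2r_0|v_j-v_k|\tau>2c_1\tau, \tag{11}$$
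if $r_0$ and $c_1$ are small. Thus $2B_j\subset\Omega_j$, with $c=c_1$ in Lemma 4. This remains true if any one $e_k$ is changed by $\pm c_1$.

*Modulation.* As long as $u$ stays near the soliton family, the implicit function theorem gives $C^1$ parameters $y_j,\gamma_j$ such that $(\eta_j,iQ_j)=0$ and $(\eta_j,\nabla Q_j)=0$. We have
$$(i\partial_t+\Delta)R_j+g(R_j)=-\mathcal T_j\Big[i(\dot y_j-v_j)\cdot\nabla Q_j+\big(\dot\gamma_j-\tfrac12v_j\cdot\dot y_j+\tfrac14|v_j|^2-\omega_j\big)Q_j\Big].$$
While $y_j\in\frac14B_j$, we also have $\|g(u)-\sum g(R_j)\|_{H^{-1}}\lesssim\|\varepsilon\|_{H^1}+e^{-c\tau}$. Differentiating the orthogonality conditions therefore gives
$$|\dot y_j-v_j|\lesssim\|\varepsilon\|_{H^1}+e^{-c\tau}.$$
In particular, $y_j$ stays in $\frac18B_j$ on any interval $[0,T]$ on which $\|\varepsilon\|_{H^1}\le\varrho$, for a fixed small $\varrho$.

On such an interval, set
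$$\delta_1=\delta+e^{-c_0D},\qquad \mathfrak e=\delta_1+\sup_t\|\varepsilon\|_{H^1},\qquad\alpha^2=\mathfrak e^2+\sup_t\sum_{j\ge1}|M_j(t)-M_j(0)|,$$
where $c_0>0$ is small. Since $M_j=\|Q_j\|_2^2+2(\eta_j,Q_j)+O(\mathfrak e^2)$, we have
$$\alpha^2\lesssim\mathfrak e,\qquad|(\eta_j,Q_j)|\lesssim\delta_1+\alpha^2 .$$
Moreover, (4) holds with $\bar M_j=M_j(0)$ and $C\alpha$ in place of $\alpha$.

*Energy.* Lemma 4 and (10) give $\mathcal S^\varphi(t)\le\mathcal S^\varphi(0)+C\alpha^2D^{-\nu}$. By Lemma 5,
$$\mathfrak e^2\lesssim\delta_1^2+\alpha^4+\alpha^2D^{-\nu}. \tag{12}$$

*Masses.* For every adapted partition,
$$\sum_j\int\varphi_j(v_j\cdot J-e_j\rho)=\sum_j(v_j\cdot P_j-e_jM_j)+O(\mathfrak e^2).$$
By Lemma 5, $\mathcal S^\varphi=S_*+O(\mathfrak e^2)$. So the sum on the right is constant in time up to $O(\mathfrak e^2)$. Apply Lemma 4 again with one $e_k$ replaced by $e_k\pm c_1$. The two signs give
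$$|M_k(t)-M_k(0)|\lesssim\mathfrak e^2+\alpha^2D^{-\nu}. \tag{13}$$

Together, (12) and (13) yield $\alpha^2\lesssim\delta_1^2+(\alpha^2+D^{-\nu})\alpha^2$. Hence $\alpha\lesssim\delta_1$, uniformly in $T$. For small $\delta_1$ this improves the assumption $\|\varepsilon\|_{H^1}\le\varrho$. Continuity and the $H^1$ blow-up criterion complete the proof. $\blacksquare$

## 4. Proof of Theorem 2

Condition (V) was needed because solitons might exchange mass through radiation. We show that under (N) this exchange is negligible.

Call $u$ *trapped on $[0,T]$* if the hypothesis of (a) holds on that interval. We assume this in §§4.1–4.4, with $\delta\le\varrho$ and $x_{j+1}-x_j\ge D$. We use the notation of §3, with $r_0$ so small that consecutive centers are at least $6r_0\tau$ apart.

The symbol $o(1)$ denotes a quantity that tends to $0$ as $\varrho\to0$ and $D\to\infty$, uniformly in $T$, with all auxiliary parameters fixed. Fix $\sigma>0$ so small that $5\sigma<\sqrt{\omega_j}$, and that the profiles, eigenfunctions and derivatives used below are $O(e^{-5\sigma|x|})$.

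### 4.1 Modulation

The implicit function theorem gives $C^1$ parameters $y_j$, $\gamma_j$, $\tilde v_j=v_j+o(1)$ and $\tilde\omega_j=\omega_j+o(1)$ such that
$$w_j(t,x)=e^{-i(\tilde v_jx/2+\gamma_j)}u(t,x+y_j)-Q_{\tilde\omega_j}(x)$$
is orthogonal to $Q$, $xQ$, $iQ'$ and $i\partial_\omega Q$, evaluated at $\omega=\tilde\omega_j$. Note that $w_j$ contains the other solitons, so it is small only locally. Let $\tilde R_j$ be the modulated solitons, and put $\varepsilon=u-\sum\tilde R_j$.

When $j$ is fixed, write $w,\omega,v,Q$ for $w_j,\tilde\omega_j,\tilde v_j,Q_{\tilde\omega_j}$. Then
$$iw_t+w_{xx}-\omega w+g(Q+w)-g(Q)=\big(im_1\partial_x+m_2+\tfrac12\dot vx\big)(Q+w)-i\dot\omega\,\partial_\omega Q, \tag{14}$$
where $m_1=\dot y_j-v$ and $m_2=\dot\gamma_j-\frac12v\dot y_j+\frac14v^2-\omega$.

Differentiate the orthogonality conditions. The terms linear in $w$ vanish, because the four test functions span an invariant subspace of the adjoint linearized operator. The resulting system is invertible since $\mathfrak m\,\mathfrak m'\ne0$. This gives the standard estimate [We]
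$$|m_1|+|m_2|+|\dot v|+|\dot\omega|\lesssim Y^2,\qquad Y:=\|e^{-\sigma|x|}w\|_2. \tag{15}$$
In particular, $y_j\in\frac14B_j$ and $Y\lesssim\|\varepsilon\|_2+e^{-c\tau}$. Orthogonality also removes the terms linear in $\varepsilon$ from the local mass and momentum:
$$M_j=\mathfrak m(\tilde\omega_j)+\int\psi_j|\varepsilon|^2+O(e^{-c\tau}),\qquad P_j=\tilde v_j\mathfrak m(\tilde\omega_j)+O(\|\varepsilon\|_{H^1}^2+e^{-c\tau}). \tag{16}$$

In this section we set $\delta_1=\delta+e^{-c_0D}$, with $c_0$ fixed in §4.3, and
$$\alpha^2=\delta_1^2+\sup_{[0,T]}\Big(\|\varepsilon\|_{H^1}^2+\sum_j|\tilde\omega_j(t)-\tilde\omega_j(0)|+\sum_j|\tilde v_j(t)-\tilde v_j(0)|\Big)=o(1).$$

### 4.2 Two stationary estimates

Let $L_\pm$ be taken at the fixed profile $Q_j$. Put
$$\mathcal A(a,b)=(L_-b,-L_+a),\qquad W=L_--L_+=2Q_j^2f'(Q_j^2).$$
Write $\|\cdot\|_A$ for the norm of $L^2(-A,A)$.

**Lemma 6.** *For every $\kappa>0$ and all sufficiently large $A$, the following hold for all $\lambda\in\mathbb R$ and all $h=(a,b)\in H^2_{\rm loc}(\mathbb R;\mathbb C^2)$ with $e^{-\sigma|x|}h\in H^1$:*
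$$\|e^{-\sigma|x|}h\|_A\le\kappa\|h'\|_A+A\|(\mathcal A-i\lambda)h\|_A+A\Big|\int_{-A}^Aa\,xQ_j\Big|+A\Big|\int_{-A}^Ab\,\partial_\omega Q_j\Big|, \tag{17}$$
$$\Big|\operatorname{Re}\int Wa\bar b\Big|\le\kappa\|e^{-\sigma|x|}h\|_{H^1}^2+A\|(\mathcal A-i\lambda)h\|_A^2. \tag{18}$$

**Proof.** Suppose that (17) fails for $A_n\to\infty$, $\lambda_n$ and $h_n$. Normalize the left side to $1$. Then $\|h_n'\|_{A_n}\le1/\kappa$, so $|h_n|\lesssim\langle x\rangle^{1/2}$ on $(-A_n,A_n)$. A subsequence converges locally uniformly to some $h=(a,b)\ne0$ with
$$h'\in L^2,\qquad\int a\,xQ_j=\int b\,\partial_\omega Q_j=0 .$$
Since $\lambda_nh_n$ is bounded in $H^{-1}_{\rm loc}$, the sequence $\lambda_n$ is bounded. So $\mathcal Ah=i\lambda h$ for some real $\lambda$.

The pair $(a,-ib)$ solves the system in (N), hence $\lambda=0$. Since $h$ does not grow exponentially, $a\in\mathbb CQ_j'$ and $b\in\mathbb CQ_j$. The two orthogonality relations force $h=0$, a contradiction.

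Suppose that (18) fails, and normalize $\|e^{-\sigma|x|}h_n\|_{H^1}=1$. The same compactness argument gives a solution of $\mathcal Ah=i\lambda h$ with $|h|\lesssim e^{\sigma|x|}$ and $\operatorname{Re}\int Wa\bar b\ne0$. Put $V=a+ib$ if $\lambda\ge0$, and $V=a-ib$ otherwise. Then
$$(L_-+|\lambda|)V=Wa .$$
Since $\sigma<\sqrt{\omega_j+|\lambda|}$, the function $V$ decays exponentially. Multiplying by $\bar V$, integrating and taking imaginary parts gives $\operatorname{Re}\int Wa\bar b=0$, a contradiction. $\blacksquare$

### 4.3 Local decay

We use the weights and the quartic estimate of [KMM, Ma]. Combining a virial estimate with a resolvent-type estimate follows the strategy of [CuM].

For large $A$, put
$$\zeta=e^{-\langle x\rangle/A},\qquad\Phi(x)=\int_0^x\zeta^2,\qquad z=\zeta w,\qquad X=Y+\|z_x\|_2 .$$
Uniformly in $A$, we have $|z(x)|\lesssim\langle x\rangle^{1/2}X$. Therefore
$$\|e^{-\sigma|x|}w\|_{H^1}+\|w_x\|_A\lesssim X,\qquad\|e^{-\sigma|x|}w\|_{L^2(|x|>A)}\lesssim e^{-\sigma A/2}X. \tag{19}$$

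**Proposition 7.** *For suitable fixed $A$ and $c_0$, we have $\int_0^TX_j^2\,dt\lesssim\alpha^2$ for every $j$, uniformly in $T$.*

**Proof.** Let $\mathcal V=\int\Phi\operatorname{Im}(\bar ww_x)$. The local conservation laws with source for $u-\tilde R_j$, written in the frame of (14), give
$$\begin{aligned}\dot{\mathcal V}={}&2\|z_x\|_2^2+\int(\log\zeta)''|z|^2-\int\zeta^2\Pi(|w|^2)-m_1\int\zeta^2\operatorname{Im}(\bar ww_x)\\&-\frac{\dot v}2\int\Phi|w|^2+(G,\,2\Phi w_x+\zeta^2w),\end{aligned}$$
where
$$G=g(Q)+g(w)-g(Q+w)+(im_1\partial_x+m_2+\tfrac12\dot vx)Q-i\dot\omega\,\partial_\omega Q .$$

We estimate the terms in turn. Constants without a subscript do not depend on $A$.

- The second term is $O(X^2/A)$, because $(\log\zeta)''=-A^{-1}\langle x\rangle^{-3}$.
- The $m_1$ term is $O(Y^2)$ by (15).
- The last term is $O(XY)$, because $|G|\lesssim e^{-4\sigma|x|}(|w|+Y^2)$ and $|\Phi|\le|x|$.

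For the nonlinear term, $|\Pi(|w|^2)|\lesssim|w|^4$. Integration by parts on each half-line gives
$$\int e^{2|x|/A}|z|^4\le2A\int e^{2|x|/A}|z|^3|z_x| .$$
By Cauchy–Schwarz, and since $|w|=o(1)$ for $|x|\le r_0\tau$,
$$\int\zeta^2|w|^4\lesssim A^2\int|w|^2|z_x|^2\le o(1)X^2+C_Ae^{-c\tau/A}.$$

For the $\dot v$ term, $\int\Phi|w|^2=c_A+o(1)$, where $c_A=\Phi(\infty)\sum_{k\ne j}\operatorname{sgn}(k-j)\mathfrak m(\omega_k)$ is a constant. Altogether,
$$\frac d{dt}\Big(\mathcal V+\frac{c_A}2v\Big)\ge\|z_x\|_2^2-CY^2-C_Ae^{-c\tau/A}.$$
By the orthogonality conditions at the other solitons,
$$\mathcal V=\tfrac12\Phi(\infty)\sum_{k\ne j}\operatorname{sgn}(k-j)(\tilde v_k-\tilde v_j)\,\mathfrak m(\tilde\omega_k)+O_A\big(\|\varepsilon\|_{H^1}^2+e^{-c\tau/A}\big).$$
If $c_0$ is small in terms of $A$, the oscillation of $\mathcal V+c_Av/2$ is therefore $O_A(\alpha^2)$. Hence
$$\int_0^TX^2\le C\int_0^TY^2+C_A\alpha^2. \tag{20}$$

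Next, identify $w=a+ib$ with $h=(a,b)$. By (14) and (15), for every fixed $A'$,
$$\|\partial_th-\mathcal Ah\|_{A'}\le o(1)X. \tag{21}$$
Let $\chi=\min(1,t,T-t)$ on $[0,T]$, extended by zero. Apply (17) to the time Fourier transform of $\chi h$, square, and use Plancherel's theorem.

The two integrals in (17), evaluated on $h(t)$, are at most $(Ce^{-\sigma A}+o(1))Y$ by orthogonality. The term containing $\dot\chi$, and the times where $\chi\ne1$, contribute $O_A(\alpha^2)$. With (19) and (21), we obtain
$$\int_0^TY^2\le C\big(\kappa^2+A^2e^{-\sigma A}+o(1)\big)\int_0^TX^2+C_A\alpha^2 .$$
Choose $\kappa$ small, then $A$ large, and combine this with (20). $\blacksquare$

**Proof of (a).** Proposition 7 gives $X_j\in L^2(0,\infty)$. By (15), $\tilde\omega_j$ and $\tilde v_j$ converge. On a bounded interval, $w_j$ is bounded in $H^1$ and Lipschitz in time with values in $H^{-1}$. It is therefore uniformly continuous in time in the supremum norm. This norm is square integrable in time, so it tends to zero. This proves local convergence.

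Now let $f(s)=O(s^2)$, and put $G_0=i\varepsilon_t+\varepsilon_{xx}+g(\varepsilon)$. We have $|g(R+\varepsilon)-g(R)-g(\varepsilon)|\lesssim|R||\varepsilon|$ for $R=\sum\tilde R_j$. With (15), this gives
$$\int|G_0|(|\varepsilon|+|\varepsilon_x|)\,dx\lesssim\sum_jX_j^2+e^{-c\tau}\in L^1(0,\infty).$$
Let $\rho_\varepsilon,J_\varepsilon$ be the mass density and current of $\varepsilon$. We use the interaction Morawetz functional of [PV, CGT],
$$\mathcal M=\iint\operatorname{sgn}(x-y)\rho_\varepsilon(y)J_\varepsilon(x)\,dx\,dy,$$
which is bounded. Apply (3) with source $G_0$, first with a mollified sign function. Since $4\rho_\varepsilon|\varepsilon_x|^2=J_\varepsilon^2+(\partial_x\rho_\varepsilon)^2$, we get
$$\dot{\mathcal M}=4\|\partial_x\rho_\varepsilon\|_2^2-4\int\rho_\varepsilon\Pi(\rho_\varepsilon)+O\Big(\int|G_0|(|\varepsilon|+|\varepsilon_x|)\Big).$$
Now $\|\rho_\varepsilon\|_\infty^3\lesssim\|\rho_\varepsilon\|_1\|\partial_x\rho_\varepsilon\|_2^2$. So the second term is $O(\int\rho_\varepsilon^4)=o(1)\|\partial_x\rho_\varepsilon\|_2^2$ and can be absorbed. It follows that $\int_0^\infty\|\varepsilon\|_\infty^6\,dt<\infty$. Uniform continuity in time, now on the whole line, gives $\|\varepsilon(t)\|_\infty\to0$. $\blacksquare$

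### 4.4 The a priori estimate

We recall the linear facts needed for (b) and (c).

- In case (b), $\mathcal L_j$ is coercive modulo $\{Q_j,iQ_j,Q_j'\}$ [We].
- In case (c), there are exponentially decaying eigenfunctions with $\mathcal AZ_j^\pm=\pm\Lambda_jZ_j^\pm$, $\Lambda_j>0$ and $(Z_j^+,iZ_j^-)=1$. The operator $\mathcal L_j$ is coercive modulo $\{iZ_j^+,iZ_j^-,iQ_j,Q_j'\}$ [CMM].

In both lists, $Q_j'$ and $iQ_j$ may be replaced by $xQ_j$ and $i\partial_\omega Q_j$. Indeed, the former pair spans $\ker\mathcal L_j$, the other test functions are orthogonal to this kernel, and $(Q_j',xQ_j)$ and $(Q_j,\partial_\omega Q_j)$ are nonzero.

In case (c), set $s_j^\pm=(w_j,iZ_j^\mp)$. By (14) and (15),
$$|\dot s_j^\pm\mp\Lambda_js_j^\pm|\lesssim\alpha^2,\qquad\text{hence}\qquad|s_j^-|\lesssim\delta_1+\alpha^2. \tag{22}$$
In case (b), set $s^\pm=0$.

**Proposition 8.** *In cases (b) and (c), a solution trapped on $[0,T]$ satisfies $\alpha\lesssim\delta_1+\sup_{[0,T]}|s^+|$.*

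**Proof.** Let $\kappa>0$ be a new small parameter. Write $\mathcal E$ for any nonnegative quantity bounded by
$$C\big(\delta_1^2+\sup|s^+|^2\big)+(C\kappa+o(1))\alpha^2,$$
with $C$ independent of $\kappa$. It suffices to prove $\alpha^2\le\mathcal E$.

Since $\tilde R_j=R_j[y_j,\gamma_j]+O_{H^1}(\delta_1+\alpha^2)$, Lemma 5 and (22) give, for every adapted partition,
$$\mathcal S^\varphi(t)-S_*\ge c\|\varepsilon(t)\|_{H^1}^2-\mathcal E,\qquad|\mathcal S^\varphi(0)-S_*|\lesssim\delta_1^2. \tag{23}$$

*Step 1: each soliton keeps its mass on average.* Differentiate $(w,Q)=0$. The quadratic term of $\operatorname{Im}g(Q+a+ib)$ is $2Qf'(Q^2)ab$. So (14) and (15) give
$$\frac d{dt}\mathfrak m(\omega)=-2\int Wab\,dx+o(1)X^2 .$$

For $2T_0\le t_*\le T$, let $\chi=\min(1,t/T_0,(t_*-t)/T_0)$ on $[0,t_*]$. Apply (18), with a length $A'$ depending on $\kappa$, to the time Fourier transform of $\chi h$. By (21) and Proposition 7,
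$$\Big|\int_0^{t_*}\chi^2\,\frac d{dt}\mathfrak m(\omega)\,dt\Big|\le\Big(C\kappa+\frac{C_\kappa}{T_0}+o(1)\Big)\alpha^2 .$$
Fix $T_0=C_\kappa/\kappa$ and integrate by parts. The averages of $\mathfrak m(\tilde\omega_j)$ over $[0,T_0]$ and over $[t_*-T_0,t_*]$, taken with the probability weights $|(\chi^2)'|$, then differ by at most $\mathcal E$.

*Step 2: the local masses are almost constant.* By (3),
$$|\dot M_j|+|\dot P_j|\lesssim\alpha^2/D\qquad(0\le j\le N).$$
These quantities thus change by $o(1)\alpha^2$ on intervals of length $2T_0$. Using the partition $(\psi_0+\psi_1,\psi_2,\dots,\psi_N)$ in (23), we get $\|\varepsilon\|_{H^1}^2\le\mathcal E$ for $t\le2T_0$.

By (16), $M_j\le\mathfrak m(\tilde\omega_j)+\mathcal E$ for $t\le T_0$, while $M_j\ge\mathfrak m(\tilde\omega_j)-\mathcal E$ at all times. Step 1 therefore gives
$$M_j(t)-M_j(0)\ge-\mathcal E\qquad(j\ge1,\ 0\le t\le T).$$
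The same holds for $j=0$, since $M_0\ge0$ and $M_0(0)\lesssim\delta_1^2$. These $N+1$ increments sum to zero. Hence
$$|M_j(t)-M_j(0)|\le\mathcal E,\qquad M_0(t)\le\mathcal E. \tag{24}$$

*Step 3: the momenta.* For $1\le j<N$, apply Lemma 4 to the two affine functions
$$x-\tfrac12(x_j+x_{j+1})-\tfrac12(v_j+v_{j+1})t\qquad\text{and}\qquad0 .$$
By (16), hypothesis (4) holds with $C\alpha$ in place of $\alpha$. We obtain a cutoff $\varphi^j$ that equals $0$ on a left half-line containing $B_j$, and $1$ on a right half-line containing $B_{j+1}$. By Lemma 4 and (24),
$$q_j(t):=\Big[\int\varphi^jJ\,dx\Big]_0^t\ge-\mathcal E .$$

Put $\varphi^0=1$, $\varphi^N=0$ and $\varphi_j=\varphi^{j-1}-\varphi^j$. This partition is adapted, and $|\int\varphi_j\rho-M_j|\le M_0$. Conservation of energy and momentum, together with (24), gives
$$\mathcal S^\varphi(t)-\mathcal S^\varphi(0)=-\frac12\sum_{j<N}(v_{j+1}-v_j)\,q_j(t)+O(\mathcal E).$$
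All the differences $v_{j+1}-v_j$ are positive. So (23) implies $\|\varepsilon\|_{H^1}^2+\sum|q_j|\le\mathcal E$.

Finally, (16), (24) and $\mathfrak m'\ne0$ bound the increments of $\tilde\omega_j$ by $\mathcal E$. The bound on the $q_j$ and (16) then do the same for $\tilde v_j$. Thus $\alpha^2\le\mathcal E$. $\blacksquare$

### 4.5 Proof of (b) and (c)

In case (b), Proposition 8 gives $\alpha\lesssim\delta_1$ as long as $u$ is trapped. For small $\delta_1$, the distance to the soliton family stays below $\varrho/2$, and the separations increase. So $u$ is trapped for all time, and (2) holds.

For (c) we use a topological argument, as in [CMM]. Let $|\vartheta|\le K\delta_1$, where $K$ is a large constant and $K\delta_1$ is small. The eigenfunction $Z_j^+$ satisfies the four orthogonality conditions, because $\Lambda_j\ne0$. Hence
$$s^+(0)=\vartheta+O(\delta_1),$$
with a constant independent of $K$.

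Let $T(\vartheta)$ be the first time at which $|s^+|\ge K\delta_1/2$. Up to that time, Proposition 8 applied to the modified data gives $\alpha\lesssim K\delta_1$, so the solution remains trapped. When $|s^+|=K\delta_1/2$, (22) gives
$$\frac d{dt}|s^+|^2\ge c(K\delta_1)^2-C(K\delta_1)^3>0 .$$

Suppose that $T(\vartheta)$ is always finite. By this transversality it is continuous, and it vanishes on the sphere $|\vartheta|=K\delta_1$. Then $\vartheta\mapsto s^+(T(\vartheta))/|s^+(T(\vartheta))|$ is a continuous map from the ball to the unit sphere. Its restriction to the boundary is homotopic to $\vartheta/|\vartheta|$, which contradicts Brouwer's theorem. So $T(\vartheta)=\infty$ for some $\vartheta$. $\blacksquare$

## 5. The cubic–quintic equation

**Proposition 9.** *For $f(s)=s-s^2$ and $0<\omega\le1/8$, we have $\mathfrak m'(\omega)>0$, and (N) holds.*

**Proof.** The argument is a stationary version of Martel's transformed virial method. The profile is given by
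$$Q^2=\frac{4\omega}{1+k\cosh(2\sqrt\omega x)},\qquad k=\sqrt{1-16\omega/3}\ge3^{-1/2}.$$
Put $q=Q^4$ and
$$S=Q\,\partial_x\,Q^{-1},\qquad M_+=-\partial_x^2+\omega-q/3,\qquad M_-=-\partial_x^2+\omega+q .$$
By [Ma, Lemmas 1 and 2], $\mathfrak m'>0$ and $S^2L_+L_-=M_+M_-S^2$.

Let $(a,b)$ be a real solution as in (N). Set $W_1=S^2b$ and $W_2=\lambda^{-1}M_-W_1$. Then $M_-W_1=\lambda W_2$ and $M_+W_2=\lambda W_1$. Both functions converge exponentially to constants at each end, and their derivatives decay exponentially. The function
$$\mathcal H=W_1'^2+W_2'^2-(\omega+q)W_1^2-(\omega-q/3)W_2^2+2\lambda W_1W_2$$
decays exponentially, by the limiting equations. It satisfies
$$\mathcal H'=-q'(W_1^2-W_2^2/3),\qquad(W_1W_1'+W_2W_2')'=2(W_1'^2+W_2'^2)-\mathcal H .$$
Using $\int\mathcal H=-\int x\mathcal H'$, and writing $P=-xq'/2\ge0$, we obtain
$$\int W_1'^2+W_2'^2+P(W_1^2-W_2^2/3)=0. \tag{25}$$

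Let $\Theta=(2\omega)^{-1/2}e^{-\sqrt{2\omega}|\cdot|}*P$, so that $\omega\Theta-\Theta''/2=P$. Integrating $W_1M_-W_1=W_2M_+W_2$ against $\Theta$ gives
$$\int\Theta(W_1'^2-W_2'^2)+P(W_1^2-W_2^2)+\Theta q(W_1^2+W_2^2/3)=0. \tag{26}$$
Subtract half of (26) from (25), and use $\int PV^2=\int\frac12qV^2+xqVV'$. This gives $\int\mathfrak q(W_1)+\frac13\mathfrak q(W_2)\le0$, where
$$\mathfrak q(V)=(1-\tfrac12\Theta)V'^2+\tfrac12xq\,VV'+\tfrac12(\tfrac12-\Theta)q\,V^2 .$$
This form is pointwise positive definite if $\Theta<\frac12$ and $x^2q<2(2-\Theta)(1-2\Theta)$.

We check both conditions. Since $\int P=\frac12\int q$,
$$0\le\Theta\le2\sqrt2\,\omega\int_{\mathbb R}\frac{dy}{(1+k\cosh y)^2}\le\frac3{4\sqrt2}\Big(\sqrt6\log(\sqrt3+\sqrt2)-2\Big)<0.43 .$$
So $2(2-\Theta)(1-2\Theta)>0.43$. With $y=2\sqrt\omega x$,
$$x^2q=\frac{4\omega y^2}{(1+k\cosh y)^2}\le\frac{y^2/2}{(3/2+y^2/4)^2}\le\frac13 .$$

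Therefore $W_1=S^2b=0$, which means $b\in\operatorname{span}(Q,xQ)$. Then $\lambda^2b=L_+L_-b=0$, so $a=b=0$. $\blacksquare$
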